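\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{On Gaussian Isoperimetry for Uniformly Subelliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\X^a$ be the diffusion with generator $\sum_{i,j}U_i(a^{ij}U_j\,\cdot)$ on a nilpotent Lie group, where $a$ is measurable and uniformly elliptic. The basic example is a divergence form diffusion together with its stochastic area. We prove that the law of $\X^a_t$ satisfies the Gaussian isoperimetric inequality and the logarithmic Sobolev inequality, with constants that depend on $a$ only through its ellipticity.

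The proof uses no curvature bound and no gradient estimate. It gives the logarithmic Sobolev inequality for the heat kernel of every symmetric diffusion on a geodesic space that obeys a parabolic Harnack inequality, including Brownian motion on the Sierpi\'nski gasket and carpet. Under volume doubling and Gaussian upper bounds, the two inequalities are equivalent. As an application, $|\nabla P_tf|\le CP_t|\nabla f|$ holds for every sub-Laplacian on a Lie group of polynomial growth.
\end{abstract}

\section{Introduction}

Let $U_1,\dots,U_d$ be left-invariant vector fields which generate the Lie algebra of a connected nilpotent Lie group $G$. Consider the diffusion $\X=\X^a$ with generator
\[
L^a=\sum_{i,j=1}^dU_i\big(a^{ij}U_j\,\cdot\big),\qquad \Lambda^{-1}I\le a\le\Lambda I,
\]
where the symmetric matrix $a$ is merely measurable. On $G=\R^d$ this is the classical diffusion in divergence form. On the free step-$2$ group $g^2(\R^d)$, with $a$ a function of the first level, it is that diffusion together with its stochastic area. Friz and Victoir \cite{FV} showed that $\X^a$ can take the place of Brownian motion as the driving signal of a differential equation. They proved Gaussian tail estimates, a Wong--Zakai theorem, large deviations and a support theorem; see \cite{CaO,ChO} for later progress. We ask how far the resemblance to a Gaussian process goes.

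Tail estimates concern the complements of balls. A Gaussian measure has much stronger properties, namely the isoperimetric inequality of Borell and Sudakov--Tsirelson \cite{Bo} and the logarithmic Sobolev inequality of Gross \cite{Gr}. These concern all sets and all functions, and they pass to products with no loss in the constants. We show that the law $\mu$ of $\X^a_t$ has both properties. For every starting point and every $t>0$,
\begin{align}
\mu(S_r)&\ge\Phi\Big(\Phi^{-1}\big(\mu(S)\big)+\frac{r}{C\sqrt t}\Big),\label{iso}\\
\Ent_\mu(f^2)&\le Ct\int|\nabla f|^2\,d\mu .\label{lsi}
\end{align}
Here $\Phi$ is the standard normal distribution function, $S_r$ is the closed $r$-neighbourhood of $S$ in the Carnot--Carath\'eodory distance, and $\nabla=(U_1,\dots,U_d)$. The constant $C$ depends only on $\Lambda$, the group and the fields $U_i$. These are statements about a fixed time, and we claim no such inequality on path space.

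Neither of the usual methods applies. The first is perturbation from a known measure. Aronson's estimates place the density of $\mu$ between two Gaussians, but their variances differ, and such bounds do not even imply a Poincar\'e inequality. (On the line, replace $e^{-y^2}$ by $e^{-2y^2}$ on a sparse sequence of unit intervals.) The second is semigroup interpolation \cite{BGL,BL}, which needs the gradient bound
\begin{equation}\label{grad}
|\nabla P_tf|\le C\,P_t|\nabla f| .
\end{equation}
For measurable $a$ this is false, since $P_tf$ need not be locally Lipschitz.

The question is difficult already for $a=I$, because a sub-Laplacian has no lower Ricci bound. Driver and Melcher \cite{DM} and Melcher \cite{Me} proved the weaker $L^p$ forms of \eqref{grad}, with $p>1$. H.-Q. Li \cite{Li} proved \eqref{grad} on the Heisenberg group, and \eqref{iso} and \eqref{lsi} follow there \cite{BBBC}; see also \cite{HZ,IKZ}. The bound was extended to groups of Heisenberg type in \cite{El,HL} and to $g^2(\R^3)$ in \cite{MZ}. These proofs of \eqref{grad} rest on sharp asymptotics of an explicit heat kernel. For general spaces, \cite{CJKS} obtains an $L^2$ form of \eqref{grad} with a different time on the right-hand side. We prove \eqref{grad} for $a=I$ on every Lie group of polynomial growth, and so for Brownian motion with any finite number of its iterated integrals.

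The recent preprint \cite{LY} studies Li--Yau inequalities on Dirichlet spaces. It obtains them for homogeneous H\"ormander operators, using Gaussian bounds on derivatives of the kernel. We do not use it, and where our conclusions for smooth operators overlap with it we claim no priority. Such derivative bounds are unavailable for measurable coefficients and on fractals. To our knowledge the inequalities proved here are new in both settings, even for $G=\R^d$.

Our main result, Theorem~\ref{main}, holds for any time-homogeneous Markov kernel with two-sided Aronson bounds, Gaussian or sub-Gaussian. The key observation is that such bounds, valid at all small times, determine the \emph{increments} of $\log p_t(x,y)$ up to constants, however far $y$ is from $x$. We prove this by inserting or deleting a short time interval in a typical piece of the bridge from $x$ to $y$. It is a stochastic version of the reparametrization argument that gives Lipschitz regularity of minimizers of autonomous Lagrangians \cite{AAB}.

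The later steps adapt known ideas. The passage from a weighted Poincar\'e inequality to entropy and isoperimetry is the method of $U$-bounds \cite{HZ,IKZ}. The local Sobolev inequality is proved by telescoping, as in \cite{HK}. The reduction of \eqref{grad} to an $L^1$ Poincar\'e inequality is in the spirit of \cite{BBBC}. The converse theorem uses Nash's logarithmic argument \cite{FS}.

The plan is the following. Section 2 fixes the class of kernels. Section 3 describes these kernels far from the diagonal, and Section 4 deduces the main inequality. In Section 5 we obtain \eqref{iso} and \eqref{lsi}, and a logarithmic Sobolev inequality for solutions of rough differential equations driven by $\X^a$. Section 6 proves \eqref{grad}. Section 7 treats general Dirichlet spaces and shows that, given the Gaussian upper bound, the lower bound is necessary.

\begin{notation}
Balls are open, $\lambda B$ is the concentric ball with $\lambda$ times the radius, and $m(x,r)=m(B(x,r))$. The mean of $f$ over $B$ with respect to $m$ is written $f_B$ or $[f]_B$. For a probability measure $\mu$ we put $\mu(f)=\int f\,d\mu$ and $\Ent_\mu(f^2)=\int f^2\log(f^2/\mu(f^2))\,d\mu$. Positive constants $c,C$ may change from line to line. In Sections 2 to 4 they depend only on the numbers $C_0,\beta_1,\beta_2$ below, and any further dependence is shown by a subscript.
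\end{notation}

\section{Aronson Kernels}

Let $(M,d)$ be a geodesic metric space whose closed balls are compact, and let $m$ be a Radon measure of full support. Fix $C_0\ge2$, $1<\beta_1\le\beta_2$, and an increasing homeomorphism $\Psi$ of $[0,\infty)$ such that
\begin{equation}\label{psi}
C_0^{-1}(R/r)^{\beta_1}\le\Psi(R)/\Psi(r)\le C_0(R/r)^{\beta_2},\qquad 0<r\le R.
\end{equation}
Set
\[
\rho_t=\Psi^{-1}(t),\qquad \omega(\xi,t)=\sup_{r>0}\Big(\frac\xi r-\frac t{\Psi(r)}\Big),\qquad \omega_t(x,y)=\omega\big(d(x,y),t\big).
\]
On groups we shall have $\Psi(r)=r^2$, so that $\rho_t=\sqrt t$ and $\omega_t=d^2/4t$. On a fractal of walk dimension $\beta$ one has $\Psi(r)=r^\beta$.

\begin{definition}
Let $p_t(x,y)$ be a Markov transition density with respect to $m$ which satisfies the Chapman--Kolmogorov equation at all points. We call it an \emph{Aronson kernel with horizon} $T\in(0,\infty]$ if, for all $x,y\in M$,
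\begin{gather}
m(x,2r)\le C_0\,m(x,r),\qquad 0<r\le\rho_T,\tag{D}\label{D}\\
\frac{e^{-C_0\omega_t(x,y)}}{C_0\,m(x,\rho_t)}\le p_t(x,y)\le\frac{C_0\,e^{-\omega_t(x,y)/C_0}}{m(x,\rho_t)},\qquad 0<t\le T.\tag{G}\label{G}
\end{gather}
No symmetry is assumed.
\end{definition}

\begin{definition}
Let $q\in\{1,2\}$. A Borel measure $\Gamma$ is a \emph{$q$-energy} of a bounded Borel function $f$ if, for every ball $B$ of radius $r\le\rho_T$,
\begin{equation}\tag{P}\label{P}
\int_B|f-f_B|^q\,dm\le C_0\,\Psi(r)^{q/2}\,\Gamma(C_0B).
\end{equation}
\end{definition}

Given $t>0$, these conditions are preserved if we replace $d,\Psi,p_s,\Gamma,T$ by
\begin{equation}\label{scale}
d/\rho_t,\qquad \Psi(\rho_t\,\cdot)/t,\qquad p_{ts},\qquad t^{q/2}\Gamma,\qquad T/t .
\end{equation}
The new $\omega_s(x,y)$ is the old $\omega_{ts}(x,y)$. Until Theorem~\ref{main} we therefore assume that $\Psi(1)=1$ and $T\ge2$, and we study the kernel at time $1$.

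\begin{lemma}\label{omega}
The function $\omega$ is finite, convex and nondecreasing in $\xi$, nonincreasing in $t$, and homogeneous of degree one in $(\xi,t)$. Moreover:
\begin{enumerate}
\item[(i)] $\omega(\xi,t/2)\le C\omega(\xi,t)$, and hence $\omega(\xi+\xi',t)\le C\omega(\xi,t)+C\omega(\xi',t)$;
\item[(ii)] $\omega(\xi,Kt)\le\varepsilon\,\omega(\xi,t)$ if $0<\varepsilon<1$ and $K\ge C_0\varepsilon^{1-\beta_2}$;
\item[(iii)] $\omega(\rho_t,t)\le C$, $\ \omega(\xi,t)\ge\xi/\rho_t-1$, and $\omega(\xi,t)\ge L\xi/\rho_t-C_0L^{\beta_2}$ for all $L\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertions follow from the definition and $\beta_1>1$. For (i), choose $\lambda$ with $\Psi(\lambda r)\ge2\lambda\Psi(r)$ for all $r$. Then
\[
\frac\xi r-\frac t{2\Psi(r)}\le\lambda\Big(\frac\xi{\lambda r}-\frac t{\Psi(\lambda r)}\Big).
\]
The second part of (i) follows from $\omega(2\xi,t)=2\omega(\xi,t/2)$. For (ii), \eqref{psi} gives
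\[
\frac\xi r-\frac{Kt}{\Psi(r)}\le\varepsilon\Big(\frac\xi{\varepsilon r}-\frac t{\Psi(\varepsilon r)}\Big).
\]
In (iii), the upper bound holds because $\zeta-\zeta^{\beta_1}/C_0$ is bounded above for $\zeta=\rho_t/r\ge1$. The lower bounds come from $r=\rho_t$ and $r=\rho_t/L$.
\end{proof}

\begin{lemma}\label{volume}
There is $\nu\ge1$ such that, for $r\le\rho_2$ and $\lambda\ge1$,
\[
m(z,\lambda r)\le e^{C\lambda}m(z,r),\qquad\text{and}\qquad m(z,\lambda r)\le C\lambda^\nu m(z,r)\ \text{ if }\lambda r\le4 .
\]
Consequently, for $b>0$ and $s\le2$,
\begin{equation}\label{integ}
\frac{e^{-b\omega_s(z,z')}}{m(z,\rho_s)}\le C_b\,\frac{e^{-b\omega_s(z,z')/2}}{m(z',\rho_s)},\qquad
\int\frac{e^{-b\omega_s(z,z')}}{m(z,\rho_s)}\,dm(z')\le C_b .
\end{equation}
\end{lemma}

\begin{proof}
For $R\ge r$ take a maximal $r/2$-separated subset $\{z_i\}$ of $B(z,R-r/4)$. The balls $B(z_i,r/4)$ are disjoint and lie in $B(z,R)$. Since $M$ is geodesic, the balls $B(z_i,r)$ cover $B(z,R+r/4)$. Thus $m(z,R+r/4)\le C_0^2m(z,R)$, and the exponential bound follows. The polynomial bound follows by iterating \eqref{D} up to radius $1$ and then using the exponential bound. Finally, \eqref{integ} follows from the exponential bound and Lemma~\ref{omega}(iii) with $L$ large.
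\end{proof}

\begin{lemma}\label{compare}
There is a constant $K\ge2$ such that the following hold for $0<s<s'\le2$.
\begin{enumerate}
\item[(i)] If $s'\le2s$, then $p_s(z,y)\ge c\,e^{-C\omega_{s'}(z,y)}p_{s'}(z,y)$.
\item[(ii)] If $Ks\le s'\le2Ks$ and $d(y,y')\le\rho_s$, then $p_s(z,y')\le Ce^{-c\,\omega_s(z,y)}p_{s'}(z,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{G} and Lemma~\ref{omega}(i). In (ii) we have $\omega_s(z,y)\le C\omega_s(z,y')+C$. Hence, for some $c_1>0$,
\[
p_s(z,y')\le C\,m(z,\rho_s)^{-1}e^{-2c_1\omega_s(z,y)}.
\]
By Lemma~\ref{omega}(ii) we can choose $K$ so that $C_0\omega_{Ks}\le c_1\omega_s$. Since $m(z,\rho_{s'})\le Cm(z,\rho_s)$, the lower bound in \eqref{G} gives $p_{s'}(z,y)\ge c\,m(z,\rho_s)^{-1}e^{-c_1\omega_s(z,y)}$.
\end{proof}

\section{The Kernel Far from the Diagonal}

Fix $x\in M$ and put
\[
u(y)=p_1(x,y),\qquad \mu=u\,m,\qquad E(y)=1+\omega_1(x,y),\qquad r(y)=\Psi^{-1}\big(1/E(y)\big).
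\]
By Lemma~\ref{omega} and \eqref{psi},
\[
d(x,y)\le E(y),\qquad c/E(y)\le r(y)\le1,
\]
and both $E$ and $r$ vary by at most a factor $C_\lambda$ on any ball of radius $\lambda$. By \eqref{integ}, $\mu(E)\le C$.

\subsection{The Idea}

For the Euclidean heat kernel and distant $y$, the density changes by a bounded factor over the time $1/E(y)$ and over the distance $r(y)\approx1/|x-y|$. It grows exponentially on these scales as time increases or as $y$ moves towards $x$. We want the same description for an Aronson kernel.

Dividing the two sides of \eqref{G} loses a factor $e^{CE(y)}$, which is useless. But the kernel is time-homogeneous, so an extra time $s$ can be spent anywhere along the way from $x$ to $y$. A typical piece of the bridge of duration about $s$ carries only a fraction $s$ of the total action. If we apply \eqref{G} to that piece alone, the mismatch of constants affects only a term of size $sE(y)$.

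\subsection{Increments in Time}

Let $\tau\in[1,2]$, $n\ge1$ and $\sigma=\tau/n$. With $z_0=x$ and $z_n=y$, the discrete bridge is the probability measure
\[
\mathbb Q(dz_1\cdots dz_{n-1})=\frac1{p_\tau(x,y)}\prod_{k=1}^np_\sigma(z_{k-1},z_k)\,dm(z_1)\cdots dm(z_{n-1}).
\]

\begin{lemma}\label{bridge}
We have
\begin{equation}\label{action}
\omega_\tau(x,y)\le\mathbb E^{\mathbb Q}\sum_{k=1}^n\omega_\sigma(z_{k-1},z_k)\le C\big(n+E(y)\big).
\end{equation}
Moreover, for $0<\sigma'\le2$,
\begin{equation}\label{surgery}
\log\frac{p_{\tau-\sigma+\sigma'}(x,y)}{p_\tau(x,y)}\ge\frac1n\sum_{k=1}^n\mathbb E^{\mathbb Q}\log\frac{p_{\sigma'}(z_{k-1},z_k)}{p_\sigma(z_{k-1},z_k)} .
\end{equation}
\end{lemma}

\begin{proof}
By convexity, the triangle inequality and homogeneity, the sum in \eqref{action} is at least $n\,\omega(d(x,y)/n,\tau/n)=\omega_\tau(x,y)$.

For the upper bound let $b=1/(2C_0)$. By \eqref{G} and \eqref{integ}, the kernel $e^{b\omega_\sigma}p_\sigma$ has integral at most $C$ in its second variable. Its value at $(z_{n-1},y)$ is at most $C/m(y,\rho_\sigma)$. Therefore
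\[
\mathbb E^{\mathbb Q}\exp\Big(b\sum_k\omega_\sigma(z_{k-1},z_k)\Big)\le\frac{C^n}{m(y,\rho_\sigma)\,p_\tau(x,y)} .
\]
Since $\rho_\sigma\ge c/n$, Lemma~\ref{volume} gives $m(y,\rho_\sigma)\ge c\,n^{-\nu}e^{-CE(y)}m(x,1)$. Also $p_\tau(x,y)\ge e^{-CE(y)}/m(x,1)$. The right-hand side is thus at most $e^{C(n+E(y))}$, and Jensen's inequality gives \eqref{action}.

For each $k$, the Chapman--Kolmogorov equation shows that
\[
\frac{p_{\tau-\sigma+\sigma'}(x,y)}{p_\tau(x,y)}=\mathbb E^{\mathbb Q}\,\frac{p_{\sigma'}(z_{k-1},z_k)}{p_\sigma(z_{k-1},z_k)} .
\]
The logarithm of the integrand is integrable, by \eqref{G} and \eqref{action}. Apply Jensen's inequality and average over $k$ to get \eqref{surgery}.
\end{proof}

\begin{proposition}\label{time}
For all $y\in M$ and $0<s\le1$,
\[
c\,sE(y)-C\le\log\frac{p_{1+s}(x,y)}{p_1(x,y)}\le C\,sE(y)+C .
\]
\end{proposition}

\begin{proof}
For the upper bound we delete time. Take $\tau=1+s$ and $n=\lfloor\tau/(2s)\rfloor\ge1$, so that $2s\le\sigma\le4s$. Put $\sigma'=\sigma-s\ge\sigma/2$. Lemma~\ref{compare}(i) gives $\log(p_{\sigma'}/p_\sigma)\ge-C-C\omega_\sigma$. By \eqref{surgery} and the upper bound in \eqref{action},
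\[
\log\frac{p_1(x,y)}{p_{1+s}(x,y)}\ge-C-\frac Cn\big(n+E(y)\big)\ge-C-CsE(y).
\]

For the lower bound we insert time. Take $\tau=1$, $n=\lceil K/s\rceil$ and $\sigma'=\sigma+s$. Then $K\le s/\sigma\le K+1$, so $K\sigma\le\sigma'\le2K\sigma$. Lemma~\ref{compare}(ii) gives $\log(p_{\sigma'}/p_\sigma)\ge c\,\omega_\sigma-C$. By \eqref{surgery} and the lower bound in \eqref{action},
\[
\log\frac{p_{1+s}(x,y)}{p_1(x,y)}\ge\frac cn\,\omega_1(x,y)-C\ge c\,sE(y)-C.\qedhere
\]
\end{proof}

\subsection{Increments in Space}

Write $B_y=B(y,r(y))$.

\begin{proposition}\label{space}
\begin{enumerate}
\item[(i)] For $\lambda\ge1$ and $y'\in\lambda B_y$ we have $C_\lambda^{-1}u(y)\le u(y')\le C_\lambda u(y)$.
\item[(ii)] There are constants $C_1,A_0\ge1$ with the following property. If $A\ge A_0$ and $E(y)\ge KA$, then some $y'\in C_1AB_y$ satisfies $u(y')\ge e^{cA}u(y)$.
\end{enumerate}
\end{proposition}

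\begin{proof}
(i) Let $s=1/(KE(y))$, so that $\rho_s\ge c\,r(y)$. If $d(y,y')\le\rho_s$, then Lemma~\ref{compare}(ii) and Proposition~\ref{time} give
\[
u(y')=\int p_{1-s}(x,z)\,p_s(z,y')\,dm(z)\le C\,p_{1+(K-1)s}(x,y)\le Cu(y).
\]
For general $y'\in\lambda B_y$, the function $r$ is comparable to $r(y)$ along a geodesic from $y$ to $y'$. Apply the last estimate at most $C_\lambda$ times along this geodesic, in each direction.

(ii) Let $s=A/E(y)\le1/K$. Proposition~\ref{time} gives
\begin{equation}\label{growth}
e^{cA-C}u(y)\le p_{1+s}(x,y)=\int u(z)\,p_s(z,y)\,dm(z).
\end{equation}
If $z\notin C_1AB_y$, then taking $r=r(y)$ in the definition of $\omega$ gives $\omega_s(z,y)\ge(C_1-1)A$. By Lemma~\ref{compare}(ii) and Proposition~\ref{time}, these points contribute to \eqref{growth} at most
\[
Ce^{-c(C_1-1)A}\,p_{1+Ks}(x,y)\le Ce^{-c(C_1-1)A+CKA}\,u(y).
\]
Fix $C_1$ so large that this is at most $u(y)$ for all $A\ge1$. By \eqref{integ} we have $\int p_s(z,y)\,dm(z)\le C$. So the remaining points contribute at most $C\sup_{C_1AB_y}u$. The claim follows for large $A$, after decreasing $c$.
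\end{proof}

\section{Functional Inequalities}

We shall prove estimates on the balls $B_y$ and then integrate over $y$. The following lemma controls the overlap.

\begin{lemma}\label{overlap}
For all $z\in M$ and $\lambda\ge1$,
\[
\int_{\{y:\,z\in B_y\}}\frac{dm(y)}{m(B_y)}\ge c,\qquad
\int_{\{y:\,z\in\lambda B_y\}}\frac{dm(y)}{m(B_y)}\le C_\lambda .
\]
If the second integral is restricted to those $y$ with $\lambda r(y)\le1$, it is at most $C\lambda^\nu$.
\end{lemma}

\begin{proof}
The first domain of integration contains $B(z,c\,r(z))$, and on this ball $m(B_y)\le Cm(z,c\,r(z))$. The second lies in $B(z,C_\lambda r(z))$, and for $y$ in it $m(z,C_\lambda r(z))\le C_\lambda m(B_y)$.

Under the restriction we have $d(y,z)<1$, so $r(y)$ and $r(z)$ are comparable independently of $\lambda$. The domain then lies in $B(z,R)$ with $R=\min(C\lambda r(z),1)$. For $y$ in the domain, Lemma~\ref{volume} gives $m(z,R)\le C\lambda^\nu m(B_y)$.
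\end{proof}

\subsection{A Weighted Poincar\'e Inequality}

\begin{proposition}\label{weighted}
If $\Gamma$ is a $q$-energy of $f$, then
\[
\int E^{q/2}\,|f-\mu(f)|^q\,d\mu\le C\int u\,d\Gamma .
\]
\end{proposition}

\begin{proof}
Put $g=f-f_{B(x,1)}$ and $J=\int E^{q/2}|g|^q\,d\mu$, which is finite because $f$ is bounded. Since $|\mu(g)|^q\le J$ and $\mu(E)\le C$, it suffices to bound $J$.

Let $A\ge A_0$, to be fixed below, and let $\lambda=C_1A+1$. Choose $R=R(A)$ so that $E(y)\ge KA$ and $C_0\lambda r(y)\le1$ whenever $d(x,y)\ge R$.

\emph{Distant points.} Let $d(x,y)\ge R$. Take $y'$ from Proposition~\ref{space}(ii) and put $B'=B(y',r(y))\subset\lambda B_y$. Lemma~\ref{volume} gives $m(B_y)\le CA^\nu m(B')$. Let $h$ be the mean of $g$ over $\lambda B_y$. By \eqref{P},
\[
D:=\int_{\lambda B_y}|g-h|^q\,dm\le C_A\,E(y)^{-q/2}\,\Gamma(C_0\lambda B_y).
\]
We also have
\[
\int_{B_y}|g|^q\,dm\le2D+2m(B_y)|h|^q,\qquad m(B')|h|^q\le2D+2\int_{B'}|g|^q\,dm .
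\]
Together these give
\[
\int_{B_y}|g|^q\,dm\le CA^\nu\int_{B'}|g|^q\,dm+C_A\,E(y)^{-q/2}\,\Gamma(C_0\lambda B_y).
\]
Multiply by $u(y)$. By Proposition~\ref{space}, we have $u\le Cu(y)$ on $B_y$, $u\ge c\,e^{cA}u(y)$ on $B'$, and $u\ge u(y)/C_A$ on $C_0\lambda B_y$. The constants on $B'$ do not depend on $A$, because $d(y,y')\le1$ makes $r(y')$ comparable to $r(y)$. Hence
\[
\int_{B_y}|g|^q\,d\mu\le CA^\nu e^{-cA}\int_{\lambda B_y}|g|^q\,d\mu+C_A\,E(y)^{-q/2}\int_{C_0\lambda B_y}u\,d\Gamma .
\]
This inequality no longer involves $y'$. Multiply it by $E(y)^{q/2}/m(B_y)$ and integrate over $\{d(x,y)\ge R\}$. On $\lambda B_y\subset B(y,1)$ the function $E$ is comparable to $E(y)$, independently of $A$. Fubini's theorem and Lemma~\ref{overlap} give
\begin{equation}\label{far}
\int_{M\setminus B(x,R+1)}E^{q/2}|g|^q\,d\mu\le CA^{2\nu}e^{-cA}J+C_A\int u\,d\Gamma .
\end{equation}
Now fix $A$ so that the coefficient of $J$ is at most $1/2$. This also fixes $R$.

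\emph{Nearby points.} Let $B^*=B(x,R+1+C_0)$. Join $x$ to $z\in B(x,R+1)$ by a bounded number of points on a geodesic, at spacing at most $1/2$. The unit balls around two consecutive points share a ball of radius $1/2$, and all these balls have measure comparable to $m(x,1)$. Applying \eqref{P} along the chain gives $\int_{B(z,1)}|g|^q\,dm\le C\Gamma(B^*)$. A bounded number of such balls cover $B(x,R+1)$. On $B^*$ the function $E$ is bounded and $u$ is comparable to $1/m(x,1)$. Therefore
\[
\int_{B(x,R+1)}E^{q/2}|g|^q\,d\mu\le C\int u\,d\Gamma .
\]
Add this to \eqref{far} and subtract $J/2$ from both sides.
\end{proof}

\subsection{An Entropy Bound}

\begin{proposition}\label{entropy}
Let $\Gamma$ be a $q$-energy of $g$. Put $\phi=|g|^q$ and suppose that $\mu(\phi)>0$. Then
\[
\int\phi\Big(\log_+\frac\phi{\mu(\phi)}\Big)^{q/2}d\mu\le C\int E^{q/2}\phi\,d\mu+C\int u\,d\Gamma .
\]
\end{proposition}

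\begin{proof}
By homogeneity we may assume $\mu(\phi)=1$. Fix $y$, write $B=B_y$ and $r=r(y)\le1$, and put
\[
N=\frac{\Gamma\big((C_0+1)B\big)}{m(B)},\qquad H=\phi_{2B}+N,\qquad \varepsilon=\frac1{4\nu}.
\]
We first show that
\begin{equation}\label{sobolev}
[\phi^{1+\varepsilon}]_B\le CH^{1+\varepsilon}.
\end{equation}
For $z\in B$ let $g_k(z)$ be the mean of $g$ over $B(z,2^{-k}r)$. By \eqref{D}, \eqref{P} and \eqref{psi},
\[
|g_{k+1}(z)-g_k(z)|^q\le C\,2^{-k/2}\,\frac{\Gamma\big(B(z,C_02^{-k}r)\big)}{m(z,2^{-k}r)} .
\]
The right-hand side is at most $C2^{k\nu}N$ on $B$. By Fubini's theorem its mean over $B$ is at most $C2^{-k/2}N$. Hence
\[
\big[\,|g_{k+1}-g_k|^{q(1+\varepsilon)}\big]_B\le C\,2^{-k/4}N^{1+\varepsilon}.
\]
Also $|g_0|^q\le C\phi_{2B}$ on $B$, and $g_k\to g$ almost everywhere by Lebesgue's differentiation theorem. Summing the telescoping series in $L^{q(1+\varepsilon)}(B)$ gives \eqref{sobolev}.

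Let $b=\phi_B\le CH$, and suppose $b>0$. Jensen's inequality for the probability measure proportional to $\phi\,m$ on $B$ gives
\[
\big[\phi\log_+(\phi/b)\big]_B\le\frac b\varepsilon\log\Big(1+\frac{[\phi^{1+\varepsilon}]_B}{b^{1+\varepsilon}}\Big)\le CH .
\]
Since $\mu(\phi)=1$, Proposition~\ref{space}(i) gives $b\le C/(u(y)m(B))$. By \eqref{G}, Lemma~\ref{volume} and $r\ge c/E(y)$, this is at most $e^{CE(y)}$. Now
\[
(\log_+\phi)^{q/2}\le1+\log_+(\phi/b)+(\log_+b)^{q/2},
\]
so that
\[
\big[\phi(\log_+\phi)^{q/2}\big]_{B_y}\le C\,E(y)^{q/2}\,\phi_{2B_y}+C\,\frac{\Gamma\big((C_0+1)B_y\big)}{m(B_y)} .
\]
This holds trivially if $b=0$. Multiply by $u(y)$ and integrate with respect to $dm(y)$. The functions $u$ and $E$ are comparable to their values at $y$ on $(C_0+1)B_y$, so Lemma~\ref{overlap} gives the result.
\end{proof}

\subsection{The Main Inequality}

We now drop the normalization of Section 2.

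\begin{theorem}\label{main}
Let $p$ be an Aronson kernel with horizon $T$. Let $x\in M$, $0<t\le T/2$ and $\mu=p_t(x,\cdot)\,m$. Let $q\in\{1,2\}$, let $\Gamma$ be a $q$-energy of a bounded function $f$, and put $g=f-\mu(f)$. Then
\begin{equation}\label{mainineq}
\int|g|^q\Big(1+\omega_t(x,\cdot)+\log_+\frac{|g|^q}{\mu(|g|^q)}\Big)^{q/2}d\mu\le C\,t^{q/2}\int p_t(x,y)\,\Gamma(dy).
\end{equation}
In particular, for $q=2$,
\begin{equation}\label{mainlsi}
\Ent_\mu(f^2)\le C\,t\int p_t(x,y)\,\Gamma(dy).
\end{equation}
The constant depends only on $C_0,\beta_1,\beta_2$.
\end{theorem}

\begin{proof}
By \eqref{scale} we may take $t=1$. The measure $\Gamma$ is also a $q$-energy of $g$, so \eqref{mainineq} follows from Propositions~\ref{weighted} and \ref{entropy}. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that $\Ent_\mu(f^2)\le\Ent_\mu(g^2)+2\mu(g^2)$. This gives \eqref{mainlsi}.
\end{proof}

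\section{Markovian Rough Paths}

Let $G$ be a connected Lie group of polynomial volume growth, for instance $\R^d$ or the free nilpotent group $g^N(\R^d)$. Let $U_1,\dots,U_d$ be left-invariant vector fields generating its Lie algebra. We equip $G$ with Haar measure $m$ and the Carnot--Carath\'eodory distance $d$. As in \cite{FV}, $\Xi(\Lambda)$ denotes the measurable symmetric matrix fields $a$ with $\Lambda^{-1}I\le a\le\Lambda I$, and $\X^a$ is the diffusion of the Dirichlet form $\int\nabla f\cdot a\nabla f\,dm$.

We use two classical facts, with $\Psi(r)=r^2$ and $T=\infty$.
\begin{itemize}
\item For $a\in\Xi(\Lambda)$ the heat kernel is continuous and is an Aronson kernel, with $C_0$ depending only on $\Lambda$ and $(G,U)$. See \cite{SaSt,St}, and \cite[Section 3.1]{FV} for $g^2(\R^d)$.
\item For $q=1,2$ and bounded Lipschitz $f$, the measure $|\nabla f|^q\,m$ is a $q$-energy of $f$. See \cite{Je} and \cite[Section 5.6]{Sa}.
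\end{itemize}

\subsection{Isoperimetry}

\begin{theorem}\label{groups}
There is a constant $C$, depending only on $\Lambda$ and $(G,U)$, with the following property. For every $a\in\Xi(\Lambda)$, every starting point and every $t>0$, the law $\mu$ of $\X^a_t$ satisfies \eqref{iso} for all Borel sets $S$ and $r>0$, and \eqref{lsi} for all bounded Lipschitz $f$.
\end{theorem}

\begin{proof}
Inequality \eqref{lsi} is \eqref{mainlsi}. For \eqref{iso} we may assume $\mu(S)>0$. Put $v(r)=\mu(S_r)$ and fix $r$ with $v=v(r)<1$. Apply \eqref{mainineq} with $q=1$ to
\[
f=\big(1-d(\cdot,S_r)/\varepsilon\big)_+ .
\]
The gradient of a Lipschitz function vanishes almost everywhere on a level set. So $|\nabla f|\le\varepsilon^{-1}1_{S_{r+\varepsilon}\setminus S_r}$ almost everywhere.

As $\varepsilon\to0$ we have $g\to1_{S_r}-v$ pointwise and $\mu(|g|)\to2v(1-v)$. Let $w=\min(v,1-v)$. Keep only the integral over whichever of $S_r$ and its complement has measure $w$. Fatou's lemma gives
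\[
w(1-w)\Big(1+\log\frac1{2w}\Big)^{1/2}\le C\sqrt t\,\liminf_{\varepsilon\to0}\frac{v(r+\varepsilon)-v(r)}\varepsilon .
\]
The left-hand side is at least $\frac12w\sqrt{\log(1/w)}\ge c\,\Phi'(\Phi^{-1}(v))$. Thus the nondecreasing function $r\mapsto\Phi^{-1}(v(r))$ has derivative at least $1/(C\sqrt t)$ almost everywhere on the interval where it is finite. Integrating gives \eqref{iso}.
\end{proof}

\begin{remark}
Theorem~\ref{main} does not use symmetry. Theorem~\ref{groups} therefore holds, with the same proof, for any time-homogeneous diffusion on $G$ with two-sided Gaussian bounds. This includes divergence form operators on $\R^d$ with bounded, uniformly elliptic, non-symmetric coefficients.
\end{remark}

\subsection{RDE Solutions}

Let $G=g^2(\R^d)$. Let $\mathcal Y$ be a compact connected manifold with a smooth volume, and let $V_1,\dots,V_d$ be smooth divergence-free vector fields on $\mathcal Y$. Assume that their brackets of length at least three span every tangent space. Let $Y$ solve the rough differential equation $dY=V(Y)\,d\X^a$ from a fixed point.

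\begin{corollary}
There is $C=C(\Lambda,V)$ such that, for all $a\in\Xi(\Lambda)$, all starting points, $0<t\le1$ and $f\in C^\infty(\mathcal Y)$,
\[
\Ent\big(f(Y_t)^2\big)\le Ct\;\mathbb E\sum_{i=1}^d|V_if(Y_t)|^2 .
\]
\end{corollary}

\begin{proof}
The fields $W_i=U_i+V_i$ on $G\times\mathcal Y$ are divergence-free. They satisfy H\"ormander's condition, since their brackets of length at most two project onto the tangent space of $G$, while their longer brackets are those of the $V_i$. The group $G$ acts on $G\times\mathcal Y$ preserving the $W_i$ and the volume, with compact quotient. By \cite{NSW,Je}, doubling and the $L^2$ Poincar\'e inequality therefore hold for the control distance, uniformly over balls of bounded radius.

Suppose first that $a$ is a mollification of an element of $\Xi(\Lambda)$. Then the equation is a Stratonovich equation, and $(\X^a,Y)$ is the symmetric diffusion with generator $\sum W_i(a^{ij}W_j\,\cdot)$; compare \cite[Section 6]{FV}. Doubling and the Poincar\'e inequality up to a fixed scale imply two-sided Gaussian bounds up to the corresponding time \cite{St,HS}. So this diffusion has an Aronson kernel with horizon $2$, and $C_0$ depends only on $\Lambda$ and $V$. Apply \eqref{mainlsi} to $f$, viewed as a function on $G\times\mathcal Y$, for which $W_if=V_if$.

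For general $a$, choose mollifications $a_n\to a$ almost everywhere. By \cite[Section 5.1]{FV}, $\X^{a_n}\to\X^a$ in law in the $\alpha$-H\"older rough path topology, for every $\alpha<1/2$. By continuity of the It\^o--Lyons map, the solutions converge in law. Both sides of the inequality pass to the limit.
\end{proof}

\section{Gradient Bounds}

Let $G$ again have polynomial growth, and let $P_t$ be the semigroup of $\sum U_i^2$. Its kernel satisfies the Gaussian gradient estimate \cite[Chapter VIII]{VSC}
\begin{equation}\label{gradkernel}
|\nabla_xp_s(x,z)|\le\frac{C}{\sqrt s\;m(x,\sqrt s)}\,e^{-d(x,z)^2/(Cs)},\qquad s>0 .
\end{equation}

\begin{theorem}\label{gradient}
There is $C=C(G,U)$ such that $|\nabla P_tf|\le CP_t|\nabla f|$ for all $t>0$ and all bounded Lipschitz $f$.
\end{theorem}

\begin{proof}
By \eqref{gradkernel}, doubling and the lower bound in \eqref{G}, there is $K'\ge2$ such that
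\[
|\nabla_xp_s(x,z)|\le Cs^{-1/2}p_{K's}(x,z)\qquad\text{for all }s,x,z.
\]
Fix $x,y,t$, and put $E=1+\omega_t(x,y)$ and $s=t/(K'E)$. The Chapman--Kolmogorov equation and Proposition~\ref{time}, rescaled by \eqref{scale}, give
\[
|\nabla_xp_t(x,y)|\le\int|\nabla_xp_s(x,z)|\,p_{t-s}(z,y)\,dm(z)\le Cs^{-1/2}p_{t+(K'-1)s}(x,y)\le C\sqrt{E/t}\;p_t(x,y).
\]
Let $\mu=p_t(x,\cdot)\,m$. Since $\int\nabla_xp_t(x,y)\,dm(y)=0$, we obtain
\[
|\nabla P_tf(x)|\le\frac C{\sqrt t}\int\big(1+\omega_t(x,\cdot)\big)^{1/2}\,|f-\mu(f)|\,d\mu .
\]
By \eqref{mainineq} with $q=1$, this is at most $C\int|\nabla f|\,d\mu=CP_t|\nabla f|(x)$.
\end{proof}

\begin{remark}
By Kuwada's duality \cite{Ku}, Theorem~\ref{gradient} is equivalent to the Wasserstein bound
\[
W_\infty\big(p_t(x,\cdot)m,\;p_t(y,\cdot)m\big)\le Cd(x,y).
\]
Thus two Brownian motions on $g^N(\R^d)$, started at $x$ and $y$, can be coupled so that at a given time their distance is almost surely at most $Cd(x,y)$.
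\end{remark}

\section{Harnack Spaces}

Let $(\mathcal E,\mathcal F)$ be a conservative, strongly local, regular Dirichlet form on $L^2(M,m)$ with a continuous heat kernel $p$. Write $\Gamma(f)$ for the energy measure, normalized to have total mass $\mathcal E(f,f)$, and put $\mu_{t,x}=p_t(x,\cdot)\,m$. On a geodesic space, \eqref{D} and \eqref{G} with $T=\infty$ are equivalent to the parabolic Harnack inequality with scale function $\Psi$ \cite{BGK}. They imply the Poincar\'e inequality \eqref{P} for $q=2$, $f\in\mathcal F$ and $\Gamma=\Gamma(f)$; see \cite{GHL,KM}.

\begin{theorem}\label{harnack}
If \eqref{D} and \eqref{G} hold with $T=\infty$, then there is $C$ such that, for all $t>0$, $x\in M$ and bounded $f\in\mathcal F+\R$,
\begin{equation}\label{hlsi}
\Ent_{\mu_{t,x}}(f^2)\le Ct\int p_t(x,\cdot)\,d\Gamma(f).
\end{equation}
\end{theorem}

\begin{proof}
The measure $\Gamma(f)$ is a $2$-energy of $f$, so \eqref{mainlsi} applies.
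\end{proof}

This covers Brownian motion on the Sierpi\'nski gasket \cite{BP} and on the Sierpi\'nski carpets \cite{BB}, with their geodesic metrics. There the tails of the heat kernel are not Gaussian, and the energy measures are singular with respect to $m$ \cite{KM}. The inequality nevertheless has the same form as on $\R^d$.

Finally, we show that the lower heat kernel bound cannot be dropped.

\begin{theorem}\label{converse}
Suppose that $d$ is the intrinsic metric of $\mathcal E$. Assume \eqref{D} and the upper bound in \eqref{G}, with $\Psi(r)=r^2$ and $T=\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] The parabolic Harnack inequality holds.
\item[(b)] The logarithmic Sobolev inequality \eqref{hlsi} holds for some $C$.
\item[(c)] For some $C$, we have $\Var_{\mu_{t,x}}(f)\le Ct\int p_t(x,\cdot)\,d\Gamma(f)$ for all $t$, $x$ and bounded $f\in\mathcal F$.
\end{enumerate}
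\end{theorem}

\begin{proof}
Theorem~\ref{harnack} shows that (a) implies (b). Applying (b) to $1+\varepsilon f$ and letting $\varepsilon\to0$ gives (c). Assume (c). By the usual chaining argument \cite{FS,St}, the Gaussian lower bound, and hence (a), follows once we show that
\begin{equation}\label{nle}
p_{4t}(y,z)\ge c/m(y,\sqrt t)\qquad\text{whenever }d(y,z)<\sqrt t .
\end{equation}
Rescale so that $t=1$ and $m(y,1)=1$. By the upper bound, there is a constant $L\ge1$ such that $\mu_{s,z}(B(z,L))\ge3/4$ for all $z$ and all $s\le2$. Write $\mu_z=\mu_{1,z}$ and $B=B(y,2L)$.

\emph{An energy bound.} Let $0<\delta<1/e$ and $\ell=\log(1/\delta)$. For $s\in[1,2]$ put
\[
v_s=p_s(y,\cdot),\qquad f_s=\log(1+v_s/\delta),\qquad \chi=e^{-d(y,\cdot)}.
\]
Then $v_s\le C$, $f_s\in\mathcal F$ and $0\le f_s\le C\ell$. Since $d$ is the intrinsic metric, $\chi\in\mathcal F$ and $\Gamma(\chi)\le\chi^2m$, while $\int\chi^2\,dm\le C$. The chain rule gives
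\[
\frac d{ds}\int\chi^2f_s\,dm=\int\chi^2\,d\Gamma(f_s)-2\int\chi\,d\Gamma(\chi,f_s)\ge\frac12\int\chi^2\,d\Gamma(f_s)-C .
\]
So there is $s\in[1,2]$ for which $f=f_s$ satisfies $\int\chi^2\,d\Gamma(f)\le C\ell$. For $z\in B$ we have $p_1(z,\cdot)\le C\chi^2$. By (c), there is $\eta\le C\sqrt\ell$ such that
\begin{equation}\label{var}
\Var_{\mu_z}(f)\le\eta^2/4\qquad\text{for all }z\in B .
\end{equation}

\emph{Oscillation of $P_1f$.} For $z\in B$ let
\[
S(z)=\{w\in B(z,L):|f(w)-P_1f(z)|\le\eta\}.
\]
Chebyshev's inequality gives $\mu_z(S(z))\ge1/2$, and so $m(S(z))\ge c$. These sets lie in $B(y,3L)$, which has bounded measure. Two of them are disjoint when the corresponding values of $P_1f$ differ by more than $2\eta$. As $P_1f$ is continuous and $B$ is connected, its oscillation on $B$ is at most $C\eta$.

\emph{A large value of $P_1f$.} Let $\Omega=\{w\in B(y,L):v_s(w)\ge1/(4m(y,L))\}$. Then $\int_\Omega v_s\,dm\ge1/2$, so $m(\Omega)\ge c$. On $\Omega$ we have $f\ge\ell-C$. By symmetry of the kernel,
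\[
\int_B\mu_z(\Omega)\,dm(z)=\int_\Omega\mu_w(B)\,dm(w)\ge\tfrac34m(\Omega).
\]
Hence $\mu_z(\Omega)\ge c$ for some $z\in B$. For this $z$, \eqref{var} gives $P_1f(z)\ge\ell-C-C\eta$.

It follows that $P_1f\ge\ell-C\sqrt\ell$ throughout $B$. Fix $\delta$ so small that this is at least $\log2$. Jensen's inequality gives $P_1f\le\log(1+p_{1+s}(y,\cdot)/\delta)$, and therefore $p_{1+s}(y,\cdot)\ge\delta$ on $B$. If $d(y,z)<1$, then
\[
p_4(y,z)\ge\int_{B(z,L)}p_{1+s}(y,w)\,p_{3-s}(w,z)\,dm(w)\ge\tfrac34\delta .
\]
This is \eqref{nle}.
\end{proof}

\end{document}
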